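\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{enumerate}

\newcommand{\defn}[1]{{\em #1}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator\ind{ind}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bC{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\newcommand{\step}[1]{\vspace{.1in}\noindent{\em Step #1\/}}
\newcommand{\topic}[1]{\vspace{.1in}\noindent{\bf #1}}

\begin{document}
\title{Lagrangian isotopy of tori in positive rational and ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Any two Lagrangian tori in $\CP^2$, or in the monotone $S^2\times S^2$, are Lagrangian isotopic \cite{dgi}. We classify Lagrangian tori up to Lagrangian isotopy in every closed symplectic 4-manifold with $c_1\cdot[\omega]>0$, using the lattice polygons which govern holomorphic curves in toric contact manifolds \cite{choi,t3}. In particular, there is only one class in any toric surface and in any blow-up of $\CP^2$ at up to nine points.
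\end{abstract}

\tableofcontents

\section{Introduction}\label{section:intro}

Two Lagrangian submanifolds are \defn{Lagrangian isotopic} if they are joined by a smooth path of embedded Lagrangians. Deciding when this happens in a symplectic 4-manifold is the Lagrangian knot problem of Eliashberg and Polterovich \cite{ep} (see \cite{ps} for a recent survey). In this paper we solve it for tori when $c_1\cdot[\omega]>0$. Some hypothesis is needed, since homologous Lagrangian tori in a simply connected manifold need not even be smoothly isotopic \cite{vidussi,fs}. Hamiltonian isotopy is a much finer relation, with infinitely many classes already among monotone tori in $\CP^2$ \cite{vianna,stv}.

Dimitroglou Rizell, Goodman and Ivrii \cite{dgi} proved that $\bR^4$, $\CP^2$ and the monotone $S^2\times S^2$ each contain a single Lagrangian isotopy class of tori. They break the spheres of a ruling along the torus to obtain a solid torus foliated by symplectic discs. They then remove its monodromy by inflating along fibres. This changes $[\omega]$, and restoring the class relies on the small homology of these manifolds. To our knowledge the problem has remained open for their blow-ups. We break curves of large genus whose class is almost proportional to $[\omega]$, and so need no bound on $b_2$.

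Let $D(a)\subset\bC$ be the closed round disc of area $a$ and $S^1=\bR/\bZ$. Give $\bC\times S^1\times\bR$, with coordinates $(z,\tau,y)$, the form $\omega_\bC+dy\wedge d\tau$. If $\iota$ is a symplectic embedding of a neighbourhood of $D(a)\times S^1\times\{0\}$ into $X$, we call the Lagrangian torus $\iota(\partial D(a)\times S^1\times\{0\})$ a \defn{tube} around the loop $\iota(\{0\}\times S^1\times\{0\})$.

\begin{thm}\label{thm:main}
Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $c_1\cdot[\omega]>0$. Every Lagrangian torus in $X$ is Lagrangian isotopic to a tube. Two Lagrangian tori are Lagrangian isotopic if and only if the images of their fundamental groups are conjugate in $\pi_1(X)$.
\end{thm}

Neither the tori nor $\omega$ are assumed monotone or rational. The hypothesis holds for every toric surface and for every symplectic form on a del Pezzo surface (see \S\ref{section:examples}).

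The boundary of a neighbourhood of a Lagrangian torus $L$ is a toric contact $T^3$. Hutchings and Sullivan \cite{t3} encoded the ends of holomorphic curves in its symplectization by lattice polygons. Choi \cite{choi} extended this to all toric contact 3-manifolds. His key idea is to cut a curve along the torus fibres. The classes of these slices describe a lattice region, intersection numbers are areas, and positivity of intersections restricts the region. We use this picture in three ways:
\begin{enumerate}[(a)]
\item A curve in a class close to $k\,PD[\omega]$ is made to pass through as many points near $L$ as possible. When the neck around $L$ is stretched, its ends form a polygon $\Lambda$ with non-empty interior. The part outside $L$ is embedded, and the number of planes in it grows linearly with $k$.
\item Positivity of slices against the edges of $\Lambda$ prevents these planes from breaking. So they move in a circle, and sweep out a solid torus which is bounded by $L$ and misses the rest of the curve.
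\item The support function of $\Lambda$ extends an inflation of the outside part across $L$. This thickens the solid torus and only rescales $[\omega]$.
\end{enumerate}

Several other ideas are borrowed. The dimension count in (a) is a Morse-Bott version of those of Taubes \cite{taubes} and Hutchings \cite{bn}. Forcing a curve to break into many pieces by constraints near a Lagrangian is due to Cieliebak and Mohnke \cite{cm}. Curves of high degree were stretched along tori by Hind and Lisi \cite{hl} and by Hind and Kerman \cite{hk}. The passage from a thick solid torus to a Lagrangian isotopy follows \cite{dgi}.

\begin{remark}
The theorem fails for $c_1\cdot[\omega]=0$, since a K3 surface can contain both null-homologous and homologically essential Lagrangian tori. We do not know whether it holds for rational or ruled surfaces with $c_1\cdot[\omega]\le0$. For these, our argument breaks down at Proposition \ref{prop:planes}.
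\end{remark}

\section{Preliminaries}\label{section:prelim}

\subsection{Review of closed curves}\label{section:closed}

Let $(X,\omega)$ be as in Theorem \ref{thm:main}. By \cite{liu,oo}, $X$ is $\CP^2$, an $S^2$-bundle over a closed orientable surface, or a blow-up of one of these. Hence $b^+=1$, and $H_2(X)$ and $\pi_1(X)$ are torsion-free. Fix classes $A_k\in H_2(X;\bZ)$ for $k\ge1$ such that $A_k-k\,PD[\omega]$ is bounded, and put
\[ N_k:=\tfrac12\big(A_k\cdot A_k+c_1(A_k)\big). \]
An \defn{exceptional sphere} is an embedded symplectic sphere of square $-1$.

\begin{prop}\label{prop:taubes}(\cite{taubes,ll,mcduff})
For all large $k$:
\begin{enumerate}[(a)]
\item $A_k\cdot E>0$ for every exceptional sphere $E$.
\item For every $\omega$-tame $J$ and any $N_k$ points of $X$, there is a $J$-holomorphic stable map in the class $A_k$ through these points, whose genus depends only on $k$.
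\end{enumerate}
\end{prop}

Indeed, $A_k/k$ is dual to a symplectic form close to $\omega$, and exceptional classes stay represented under deformation. This gives (a). The Seiberg-Witten invariant of $A_k$ equals its wall-crossing number. This is $\pm1$ if $X$ is rational, and $\pm(1+A_k\cdot F)^g$ if $X$ is ruled over a surface of genus $g$ with fibre $F$. Taubes' theorem then gives a connected embedded curve for generic data, and Gromov compactness gives (b).

\subsection{Morse-Bott theory}\label{section:mb}

Fix a Lagrangian torus $L\subset X$. Since $L\cdot L=0$, $\omega(L)=0$ and $b^+=1$, we have $[L]=0$. Identify a neighbourhood of $L$ with $\{|p|\le 2r\}$ in $T^*T^2=\bR^2_p\times(\bR^2/\bZ^2)_q$, where $\omega=\sum dp_i\wedge dq_i$. Writing $p=e^s(\cos\theta,\sin\theta)$ identifies $\{p\ne0\}$ with the symplectization $\bR\times Y$ of
\[ Y=S^1_\theta\times T^2,\qquad \lambda=\cos\theta\,dq_1+\sin\theta\,dq_2. \]

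For a primitive $v\in\bZ^2$, let $\theta_v$ be its argument, $v^\perp$ its rotation by $\pi/2$, and $\tau_v:=v^\perp\cdot q\in\bR/\bZ$. The level sets of $\tau_v$ in the torus $T_v:=\{\theta=\theta_v\}\subset Y$ are called the \defn{geodesics} in the direction $v$. They form a Morse-Bott circle of embedded Reeb orbits of action $|v|$, and all embedded orbits arise in this way. If we write $p=xv+yv^\perp$, then
\begin{equation}\label{eq:coords}
\omega=dx\wedge d(v\cdot q)+dy\wedge d\tau_v .
\end{equation}

\topic{Curves.} Choose an $\bR$-invariant $\lambda$-compatible $J$ on $\bR\times Y$. Extend it compatibly from $\{0<|p|\le2r\}$ to $W:=X\setminus L$, and from $\{|p|\ge r\}$ to $T^*T^2$. A \defn{curve} is a non-constant finite energy $J$-holomorphic map from a connected punctured Riemann surface to $W$, $\bR\times Y$ or $T^*T^2$, up to reparametrization. Every curve covers a \defn{simple} (somewhere injective) one. Its ends converge exponentially to covers of \defn{trivial cylinders} $\bR\times\gamma$ over geodesics $\gamma$ \cite{mb}.

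For a curve $u$, let $\chi(u)$ be the Euler characteristic of its punctured domain and $n^\pm(u)$ its numbers of positive and negative ends. Let $c(u)$ be its first Chern number relative to the complex frame $\partial_{q_1},\partial_{q_2}$ on the ends. In $W$ this is half the Maslov index, and in the other two manifolds it is zero. When the ends are free to move in their families, the Fredholm index is \cite{mb,wendl}
\begin{equation}\label{eq:ind}
\ind(u)=2c(u)-\chi(u)+n^+(u).
\end{equation}
By Stokes' theorem and $u^*d\lambda\ge0$, a curve $u$ in $W$ satisfies
\begin{equation}\label{eq:action}
\text{(total action of the ends of $u$)}\le\frac1r\int_u\omega.
\end{equation}

\topic{The intersection pairing.} Compactify each cylindrical end by a copy of $Y$. A curve then has a homology class relative to a finite union of tori $T_v$. For two such classes, let $u\cdot u'$ be their intersection number after the boundary of $u'$ is pushed slightly along $\partial_\theta$. This is the symmetric pairing $Q$ of \cite[\S3.3]{bn} for the trivialization of $\ker\lambda$ by $\partial_\theta$, as in \cite{choi}.

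\begin{lem}\label{lem:int}
Let $u$ and $u'$ be distinct simple curves in the same manifold.
\begin{enumerate}[(a)]
\item $u\cdot u'\ge0$. If equality holds, $u$ and $u'$ are disjoint and no geodesic carries a negative end of both.
\item $u\cdot u\ge c(u)-\chi(u)$. If equality holds, $u$ is embedded, and its negative ends have multiplicity one and lie on distinct geodesics.
\end{enumerate}
\end{lem}

\begin{proof}
Over a cover of a geodesic, consider the solutions $e^{\mu s}\phi$ of the linearized equation, where $\phi$ is an eigenfunction of the asymptotic operator. We claim that
\begin{equation}\label{eq:wind}
\mathrm{wind}(\phi)\ge1\ \text{ if }\mu>0,\qquad \mathrm{wind}(\phi)\le0\ \text{ if }\mu<0.
\end{equation}
The winding number increases with $\mu$ and takes each value twice \cite{hwz}. For the structure $J\partial_{p_i}=|p|^{-1}\partial_{q_i}$, the cylinders on which $y$ and $\tau_v$ are constant are holomorphic. Varying $\tau_v$ and $y$ gives the two solutions of winding zero, with $\mu=0$ and $\mu=-1$. This proves \eqref{eq:wind} for one $J$. It follows for all $J$, because the kernel of the asymptotic operator is always one-dimensional.

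The relative intersection and adjunction formulas \cite[\S3.3]{bn} read
\begin{align*}
u\cdot u'&=\#(u\cap u')+\ell_--\ell_+,\\
u\cdot u&=c(u)-\chi(u)+2\delta(u)+w_--w_+ .
\end{align*}
Here $\delta(u)\ge0$ counts singularities, and $\ell_\pm$ and $w_\pm$ are the total linking numbers and writhes of the braids formed by the positive and negative ends. By \cite{siefring}, the difference of two sheets over the same geodesic is asymptotic, on a common cover, to a decaying solution $e^{\mu s}\phi$. Each such pair of sheets contributes a positive multiple of $\mathrm{wind}(\phi)$ to $\ell_\pm$ or $w_\pm$. Both parts now follow from \eqref{eq:wind}.
\end{proof}

\topic{Genericity.} A \defn{configuration} is a finite set $\cU$ of simple curves in the three manifolds, containing no trivial cylinder and no two curves related by translation in $s$. For this purpose, a curve in $T^*T^2$ which misses $\{|p|<r\}$ is regarded as a curve in $\bR\times Y$. Let $\Gamma(\cU)$ be the set of geodesics which carry an end of a member of $\cU$.

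\begin{lem}\label{lem:generic}
We can choose $J$ and points $z_1,z_2,\dots\in\{|p|<r\}\subset T^*T^2$ so that the following holds. Suppose a configuration $\cU$ passes through $N$ of the points. Consider the deformations of $\cU$ which still pass through them, and in which ends sharing a geodesic continue to share one. These form a transversely cut out manifold of dimension
\begin{equation}\label{eq:dim}
d(\cU)=\sum_{u\in\cU}\big(2c(u)-\chi(u)-n^-(u)\big)+|\Gamma(\cU)|-2N .
\end{equation}
In particular $d(\cU)\ge0$.
\end{lem}

\begin{proof}
This is the usual Sard-Smale argument. The universal linearized operator is surjective already on sections which decay exponentially at the punctures. In $\bR\times Y$ this is the argument of \cite{dragnev}. In $W$ and $T^*T^2$ it holds because each curve has an injective point where $J$ is unconstrained; note that no curve in $W$ stays in $\{|p|\le 2r\}$, by the maximum principle. So the map recording the asymptotic geodesics is a submersion on the universal moduli space.

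Choose $J$ generically on $\bR\times Y$, then choose its two extensions generically, and finally choose the points. Only countably many conditions are imposed. The coincidences of ends have codimension $\sum(n^++n^-)-|\Gamma(\cU)|$, and each point has codimension two. Now \eqref{eq:dim} follows from \eqref{eq:ind}.
\end{proof}

We fix such $J$ and $z_i$ once and for all. They do not depend on $k$.

\topic{Holomorphic buildings.} Stretch the neck along $\{|p|=r\}$ and apply Proposition \ref{prop:taubes}(b) to $z_1,\dots,z_{N_k}$. By the compactness theorem of \cite{behwz}, we obtain a building in the class $A_k$. It has a top level in $W$, possibly some levels in $\bR\times Y$, and a bottom level in $T^*T^2$ which contains the $N_k$ points. Ends of adjacent levels are matched along the same orbits. We regard each level as a sum of distinct simple curves with positive multiplicities, and write the top level as
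\[ \cC_k=\sum m_iC_i . \]
Then $\cC_k$ represents the image of $A_k$ in $H_2(X,L)$, so it has area $\omega(A_k)$ and $c(\cC_k)=c_1(A_k)$. The self-pairings of all the levels add up to $A_k\cdot A_k$.

\section{Proof of the main theorem}\label{section:main}

\begin{definition}
Consider finitely many ends, with total multiplicity $m_w$ in each direction $w$, such that $\sum m_ww=0$. Their \defn{polygon} is the convex lattice polygon, possibly a segment, whose edges in counterclockwise order are the vectors $m_ww^\perp$. It is defined up to translation. We write $\Lambda_k$ for the polygon of the ends of $\cC_k$.
\end{definition}

A polygon has non-empty interior exactly when the directions $w$ with $m_w>0$ positively span $\bR^2$.

\subsection{Positivity}\label{section:pos}

\begin{lem}\label{lem:nonneg}
Every simple curve $u$ satisfies $u\cdot u+c(u)\ge0$. It also satisfies $u\cdot u\ge0$ unless it is an exceptional sphere in $W$.
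\end{lem}

\begin{proof}
In $\bR\times Y$ and $T^*T^2$ we have $c(u)=0$. There are no closed curves by exactness, and no planes because geodesics are not contractible. So $u\cdot u\ge-\chi(u)\ge0$.

In $W$ we have $2c(u)-\chi(u)\ge0$ by Lemma \ref{lem:generic}. Lemma \ref{lem:int}(b) then gives $u\cdot u+c(u)\ge0$ and $2\,u\cdot u\ge-\chi(u)$. If the integer $u\cdot u$ is negative, then $\chi(u)=2$ and all these inequalities are equalities. Hence $u$ is an embedded sphere of square $-1$.
\end{proof}

The next lemma contains the two facts we need from the lattice picture (cf.\ \cite[Proposition 3.2 and Lemma 3.5]{choi}). Let $Z_w$ denote a trivial cylinder over a geodesic in the direction $w$.

\begin{lem}\label{lem:slice}
\begin{enumerate}[(a)]
\item Let $u$ be a curve in $\bR\times Y$ without negative ends. If the primitive vectors $w_1,\dots,w_l$ positively span $\bR^2$, then $u\cdot Z_{w_j}>0$ for some $j$.
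\item If the polygon of a curve $u$ in $T^*T^2$ is a segment, then $u\cdot u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For each $\theta$ at which $u$ has no end, let $\sigma(\theta)\in H_1(T^2)=\bZ^2$ be the class of the slice $u\cap(\bR\times\{\theta\}\times T^2)$. Orient the slices so that $u\cdot Z_w=\det(w,\sigma(\theta_w))$. If $u$ has ends at $\theta_w$, the same formula holds with $\theta_w$ slightly displaced.

The class $\sigma$ is locally constant, except that it jumps by $\pm m_ww$ at $\theta_w$. The sign is the same at every jump, because all ends are positive. So $h(w):=u\cdot Z_w$ extends to a continuous, positively homogeneous, piecewise linear function on $\bR^2$ which is either convex or concave. It is not linear, since $u$ has an end.

By Lemma \ref{lem:int}(a), $h\ge0$. A concave $h$ would satisfy $h(w)+h(-w)\le0$ and so vanish. Thus $h$ is convex, and it is the support function of the polygon of $u$. If every $h(w_j)$ were zero, convexity would give $h\le0$, and again $h$ would vanish.

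(b) Let the directions of the ends be $\pm v$. Relative to $T_v\cup T_{-v}$, the curve $u$ is homologous to a multiple of the cylinder $\{p\in\bR v,\ \tau_v=b\}$ for any $b$. These cylinders are pairwise disjoint, including their boundaries.
\end{proof}

\subsection{Structure of the top level}\label{section:top}

\begin{prop}\label{prop:top}
For large $k$, the top level $\cC_k=\sum m_iC_i$ has the following properties.
\begin{enumerate}[(a)]
\item $C_i\cdot C_j=0$ for $i\ne j$, and $C_i\cdot C_i=c(C_i)-\chi(C_i)\ge0$. In particular, the $C_i$ are embedded and disjoint, and all their ends have multiplicity one and lie on distinct geodesics.
\item $c(C_i)\le1$. If equality holds, then $C_i$ has genus zero and $m_i=1$.
\item $\Lambda_k$ has non-empty interior.
\end{enumerate}
\end{prop}

\begin{proof}
Form a configuration $\cU$ from the simple curves in all levels of the building, by discarding trivial cylinders and keeping one curve from each set of translates.

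\step{1.} Every $\gamma\in\Gamma(\cU)$ carries a negative end of a member of $\cU$. Indeed, a positive end at $\gamma$ is matched with a negative end of a component one level higher. If that component covers a trivial cylinder, it has a positive end at $\gamma$ and we continue upwards. The top level has no positive ends, so the process stops. Hence $|\Gamma(\cU)|\le\sum n^-(u)$. By \eqref{eq:dim} and Lemma \ref{lem:int}(b),
\begin{equation}\label{eq:lower}
2N_k+d(\cU)\le\sum_{u\in\cU}\big(2c(u)-\chi(u)\big)\le\sum_{u\in\cU}\big(u\cdot u+c(u)\big).
\end{equation}

\step{2.} We bound the right side by $2N_k$. Write $\cC_k=\cC'+\mathcal E$, where $\mathcal E$ consists of the exceptional spheres. By Proposition \ref{prop:taubes}(a), $\mathcal E\cdot\cC_k=\mathcal E\cdot A_k\ge0$. By Lemma \ref{lem:int}(a), $\mathcal E\cdot\cC'\ge0$. So $\cC_k\cdot\cC_k\ge\cC'\cdot\cC'$. Summing over the curves of $\cC'$, we get
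\begin{align}\label{eq:upper}
\cC_k\cdot\cC_k+c(\cC_k)\ge{}&\sum_i\big(C_i\cdot C_i+c(C_i)\big)+c(\mathcal E)+\sum_{i\ne j}m_im_j\,C_i\cdot C_j\nonumber\\
&+\sum_i(m_i-1)\big(m_i\,C_i\cdot C_i+(C_i\cdot C_i+c(C_i))\big).
\end{align}
Every term on the right is non-negative by Lemmas \ref{lem:int} and \ref{lem:nonneg}. An exceptional sphere contributes zero to the right side of \eqref{eq:lower}. By the same two lemmas, the self-pairing of each lower level is at least the sum of $u\cdot u$ over the members of $\cU$ taken from it. Adding up the levels gives
\[ \sum_{u\in\cU}\big(u\cdot u+c(u)\big)\le A_k\cdot A_k+c_1(A_k)=2N_k. \]

\step{3.} It follows that $d(\cU)=0$, that equality holds throughout \eqref{eq:lower}, and that all terms on the right of \eqref{eq:upper} after the first sum vanish. Thus $\mathcal E=0$, part (a) holds, and $m_i>1$ is possible only if $c(C_i)=0$.

The tangent space to the manifold in Lemma \ref{lem:generic} is zero. It contains all infinitesimal deformations of $C_i$ which fix its asymptotic geodesics, so $\ind(C_i)\le n^-(C_i)$. By \eqref{eq:ind} this means $c(C_i)\le1-\mathrm{genus}(C_i)$, which proves (b).

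\step{4.} Since $d(\cU)=0$, the configuration contains no curve in $\bR\times Y$, as such a curve could be translated. So the bottom level has the same geodesics and total multiplicities as $\cC_k$. By \eqref{eq:action}, it consists of $O(k)$ simple curves.

Suppose $\Lambda_k$ is a segment. By Lemmas \ref{lem:slice}(b) and \ref{lem:int}(b), each of these curves has $\chi\ge0$ and so is a cylinder. By \eqref{eq:dim}, a cylinder passes through at most one of the points $z_i$. Then $N_k=O(k)$. This is false for large $k$, because $[\omega]^2>0$.
\end{proof}

\subsection{A circle of planes}\label{section:planes}

\begin{prop}\label{prop:planes}
There are a relative homology class $\beta$, a primitive vector $v$, a number $\epsilon>0$ and an infinite set $\cK$ of integers such that, for $k\in\cK$:
\begin{enumerate}[(a)]
\item At least $\epsilon k$ of the curves of $\cC_k$ are planes in the class $\beta$, each with an end of multiplicity one in the direction $v$.
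\item $c(\beta)=1$, $\beta\cdot\beta=0$, and $\beta\cdot C_i=0$ for every curve $C_i$ of $\cC_k$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $e:=c_1\cdot[\omega]>0$. By Proposition \ref{prop:top}(b), at least $c_1(A_k)=ke+O(1)$ of the curves $C_i$ have $c=1$ and genus zero. The total area is $k[\omega]^2+O(1)$. So for large $k$, at least $ke/3$ of these curves have area at most $2[\omega]^2/e$.

By \eqref{eq:action}, genus zero curves with this area bound have boundedly many ends, in a fixed finite set of directions. By compactness \cite{behwz}, they represent only finitely many classes relative to the corresponding tori. Hence there are $\epsilon>0$ and a class $\beta$ which is represented by at least $\max(2,\epsilon k)$ of the $C_i$, for infinitely many $k$.

Each $C_i$ differs from one of these representatives, so Proposition \ref{prop:top}(a) gives (b). It also shows that each representative $C$ satisfies
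\[ 0=\beta\cdot\beta=c(C)-\chi(C)=n^-(C)-1 . \]
So $C$ is a plane. The direction of its end is determined by $\partial\beta$.
\end{proof}

Let $\cM$ be the moduli space of all planes in $W$ in the class $\beta$. They are simple because $c(\beta)=1$, and embedded by Lemma \ref{lem:int}(b). By Lemma \ref{lem:generic}, $\cM$ is a 1-manifold. Let $ev:\cM\to\bR/\bZ$ record the value of $\tau_v$ on the asymptotic geodesic.

\begin{prop}\label{prop:circle}
The map $ev$ is a diffeomorphism, and the planes of $\cM$ foliate a hypersurface in $W$. For $k\in\cK$, a curve of $\cC_k$ which is not in $\cM$ is disjoint from this hypersurface and has no end in the direction $v$.
\end{prop}

\begin{proof}
\step{1.} We show that $\cM$ is compact. A sequence in $\cM$ has a subsequence converging to a building of genus zero with a single unmatched negative end. Call its top level $B_0$, and its levels in $\bR\times Y$, if any, $B_1,\dots,B_l$. Fix $k\in\cK$ and let $m_w$ be the total multiplicity of the ends of $\cC_k$ in the direction $w$. Then
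\[ 0=\beta\cdot\cC_k=B_0\cdot\cC_k+\sum_{j\ge1}\sum_wm_w\,B_j\cdot Z_w . \]
The curves $C_i$ and $Z_w$ have non-negative self-pairing, so every component of the building contributes non-negatively to this sum. By Proposition \ref{prop:top}(c) and Lemma \ref{lem:slice}(a), every non-constant component of $B_1,\dots,B_l$ therefore has a negative end.

The components form a tree, which we root at the unmatched end. Suppose an end of a component of $B_0$ leads away from the root. The lowest level of the branch beyond that end contains a non-constant component without negative ends, which is impossible. So each non-constant component of $B_0$ is a plane or a sphere. It covers a simple plane or sphere, which has $c\ge1$ because its index is non-negative.

Since $c(\beta)=1$, there is only one such component. It is a plane, and its end has class $v$ in $H_1(T^2)$. The lower levels then have zero $d\lambda$-area and multiplicity one, so they are trivial cylinders. By stability they are absent, and the limit lies in $\cM$.

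\step{2.} A non-zero tangent vector to $\cM$ at $P$ is a section $\nu$ of the normal bundle of $P$ which solves a linear Cauchy-Riemann equation \cite{wendl}. Its zeros are isolated and positive. The normal bundle has relative Chern number $c(P)-\chi(P)=0$, so the number of zeros is minus the winding number of $\nu$ at the end.

If $d\,ev(\nu)=0$, then $\nu$ decays and this number is negative by \eqref{eq:wind}. Hence $d\,ev(\nu)\neq0$. So $\nu$ converges to a non-zero vector tangent to $T_v$, its winding number is zero, and it vanishes nowhere.

\step{3.} By Steps 1 and 2, $ev$ is a covering map. Since $\beta\cdot\beta=0$, Lemma \ref{lem:int}(a) shows that distinct planes of $\cM$ are disjoint and have distinct geodesics. Thus $ev$ is a diffeomorphism, and by Step 2 the planes foliate an embedded hypersurface. The last assertion follows from $\beta\cdot C_i=0$ and Lemma \ref{lem:int}(a), because every geodesic in the direction $v$ carries the end of a plane of $\cM$.
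\end{proof}

Next we straighten this hypersurface near $L$. Complete $\tau_v$ to integral linear coordinates $(\varphi,\tau_v)$ on $T^2$. For $s\ll0$, the plane $ev^{-1}(b)$ is a graph
\[ \theta=\theta_v+f(s,\varphi,b),\qquad \tau_v=b+g(s,\varphi,b). \]
The planes depend smoothly on $b$ in exponentially weighted spaces, so $f$ and $g$ tend to zero with all derivatives as $s\to-\infty$. Let $\kappa(s)$ be a cutoff function equal to $1$ for $s\le s_0-1$ and to $0$ for $s\ge s_0$, and set
\[ \Psi(s,\theta,\varphi,b):=(s,\ \theta+\kappa f,\ \varphi,\ b+\kappa g). \]
For $s_0\ll0$, this extends by the identity to a diffeomorphism of $W$, which is $C^1$-close to the identity in the cylindrical metric. As $e^{-s}\omega$ is invariant under translation, $\omega$ tames $\Psi^*J$.

From now on we replace $J$ by $\Psi^*J$, and every curve in $W$ by its preimage. Ends still converge smoothly to trivial cylinders, and near $L$ the planes of $\cM$ are exactly trivial cylinders. Their union with $L$ is therefore a smooth solid torus $M$ with the following properties.
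\begin{enumerate}[(i)]
\item $\partial M=L$, and near $L$ it equals $\{x\ge0,\ y=0\}$ in the coordinates \eqref{eq:coords}.
\item There is a fibration $\tau:M\to S^1$ by symplectic discs, with $\tau=\tau_v$ near $L$.
\end{enumerate}
Fix $x_1>0$ such that these descriptions hold for $x\le2x_1$. Let $M'$ be the solid torus obtained from $M$ by removing the collar $\{x<x_1\}$. Note that $M$ and $M'$ do not depend on $k$.

\subsection{Inflation}\label{section:inflation}

We now inflate along $\cC_k$ (cf.\ \cite{mcduff}), spreading its planes evenly over $M$. Write $m_w$ for the total multiplicity of the ends of $\cC_k$ in the direction $w$. In particular $m_v\ge\epsilon k$.

\begin{prop}\label{prop:inflate}
Let $K\subset X\setminus M$ be compact. There is $\delta>0$ such that, for every $k\in\cK$, there is a closed 2-form $\eta$ on $X$ with the following properties.
\begin{enumerate}[(a)]
\item $[\eta]=PD(A_k)$.
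\item $\omega+\zeta+t\eta$ is symplectic for all $t\ge0$ and all closed 2-forms $\zeta$ supported in $K$ with $\|\zeta\|_{C^0}<\delta$.
\item On a collar $M'\times(-\rho,\rho)$ disjoint from $K$,
\[ \omega=\omega|_{M'}+dy\wedge d\tau,\qquad \eta=m_v\,\psi_v'(y)\,dy\wedge d\tau, \]
where $\psi_v$ is non-decreasing, and equals $0$ near $-\rho$ and $1$ near $\rho$.
\item $\eta$ restricts to zero on each torus $\{p=xv\}$ with $0\le x\le x_1$.
\end{enumerate}
\end{prop}

\begin{proof}
The $J$-complex lines over $K$ and their $\omega$-orthogonal complements form a compact set of oriented symplectic planes. Choose a neighbourhood $\cO$ of this set and $\delta>0$ so that, whenever $\|\zeta\|_{C^0}<\delta$, the form $\omega+\zeta$ is non-degenerate and is positive on the planes in $\cO$. These choices are independent of $k$. To prove (b), it suffices to arrange that
\begin{equation}\label{eq:wedge}
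(\omega+\zeta)\wedge\eta\ge0,\qquad \eta\wedge\eta\ge0 .
\end{equation}

Let $C_i$ range over the curves of $\cC_k$ which are not in $\cM$. By Propositions \ref{prop:top} and \ref{prop:circle}, their ends are graphs over distinct trivial cylinders, in directions other than $v$. Cut these graphs off very close to $L$, away from $K$. The $C_i$ remain embedded, symplectic, and disjoint from each other and from $M$. They now agree with trivial cylinders on $\{|p|\le3r_0\}$, for some $r_0$ with $3r_0<x_1|v|$ such that this set misses $K$. We build $\eta$ in pieces, taking $\rho\ll r_0$ and all tubular neighbourhoods thin enough to be disjoint over $X\setminus\{|p|<r_0/2\}$.

\step{1: near $C_i$.} On an end in the direction $w$, the coordinates $(y,\tau_w)$ of \eqref{eq:coords} trivialize the symplectic normal bundle of $C_i$. The relative Euler number is $C_i\cdot C_i\ge0$. So the bundle has a connection form $\alpha$, trivial on the ends and with integral one on each circle, such that $d\alpha=-\pi^*\Omega$ with $\Omega\ge0$. Here $\pi$ is the projection to $C_i$.

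Let $a$ denote the area enclosed by a circle in a fibre. By the symplectic neighbourhood theorem, relative to the ends, $\omega=\pi^*(\omega|_{C_i})+d(a\alpha)$ near $C_i$. Choose a non-increasing function $F(a)$ with small support which equals $1$ near $0$. On the complement of $\{|p|<2r_0\}$, put
\[ \eta:=-m_i\,d(F\alpha)=m_i\big(-F'\,da\wedge\alpha+F\,\pi^*\Omega\big). \]
This is $m_i$ times a Thom form of $C_i$, and $\eta\wedge\eta\ge0$.

The first inequality in \eqref{eq:wedge} holds wherever $\omega+\zeta$ is positive on the horizontal and vertical planes. This is clear where $\zeta=0$. Over $K$ it holds because these planes lie in $\cO$ when the neighbourhood is thin. Along the ends in the direction $w$, the forms just defined add up to $g_w(y,\tau_w)\,dy\wedge d\tau_w$, where $g_w\ge0$ is supported in $\{|y|<\rho\}$ and has integral $m_w$.

\step{2: near $L$.} Let $h$ be the convolution of the support function of $\Lambda_k$ with a non-negative bump function of integral one and very small support. On $\{|p|\le r_0\}$ put
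\[ \eta:=d(\nabla h(p)\cdot dq). \]
Since $h$ is convex, \eqref{eq:wedge} holds, and $\eta$ restricts to zero on every torus $\{p=\text{const}\}$.

The support function is linear between the rays spanned by the directions of the ends. Near the ray through $w$, it is a linear function plus $m_w\max(0,w^\perp\cdot p)$. So for $|p|\ge r_0/2$, the form $\eta$ vanishes outside the strips $\{|y|<\rho\}$ around these rays. On the strip around $w$ it equals
\[ m_w\,\psi_w'(y)\,dy\wedge d\tau_w, \]
with $\psi_w$ non-decreasing from $0$ to $1$.

\step{3: near $M$.} The kernel of $\omega|_M$ is transverse to the fibres of $\tau$. By the neighbourhood theorem for hypersurfaces, $M\setminus\{|p|<r_0/2\}$ has a collar on which $\omega=\omega|_M+dy\wedge d\tau$. We may take it to agree with \eqref{eq:coords} for $x\le x_1$. Extend the form of Step 2 over this collar by $m_v\psi_v'(y)\,dy\wedge d\tau$. This satisfies \eqref{eq:wedge}, and gives (c) and (d).

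\step{4: interpolation.} For $w\ne v$, the functions $g_w$ and $m_w\psi_w'$ have the same integral over the annulus $(-\rho,\rho)\times S^1$. Hence $(g_w-m_w\psi_w')\,dy\wedge d\tau_w=d\alpha_w$ for a compactly supported 1-form $\alpha_w$ on this annulus. Let $\kappa(x)$ rise from $0$ to $1$ in the part of the strip where $r_0<|p|<2r_0$. There we put
\begin{align*}
\eta&:=m_w\psi_w'\,dy\wedge d\tau_w+d(\kappa\alpha_w)\\
&=\big((1-\kappa)m_w\psi_w'+\kappa g_w\big)\,dy\wedge d\tau_w+\kappa'\,dx\wedge\alpha_w .
\end{align*}
This involves only $dx$, $dy$ and $d\tau_w$, so $\eta\wedge\eta=0$. By \eqref{eq:coords}, $\omega\wedge dx\wedge\alpha_w=0$, so $\omega\wedge\eta\ge0$. Extending by zero, we obtain a closed form on $X$ satisfying (b), (c) and (d).

Finally, since $[L]=0$, every class in $H_2(X)$ is represented by a surface $S$ which misses $\{|p|\le3r_0\}$. Outside this set, $\eta$ is a combination of Thom forms of the curves of $\cC_k$, averaged over $\cM$ in the case of the planes. So $\int_S\eta=S\cdot\cC_k=S\cdot A_k$, which proves (a).
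\end{proof}

\subsection{Reduction to a tube}\label{section:tubes}

\begin{lem}\label{lem:slab}
There is a constant $H_0$ with the following property. If $I\subset\bR$ is an interval of length greater than $H_0$, then each torus $\partial M'\times\{y\}$ is Lagrangian isotopic to a tube in $(M'\times I,\ \omega|_{M'}+dy\wedge d\tau)$.
\end{lem}

\begin{proof}
Since $\omega$ vanishes on $\partial M'$, all fibres of $\tau:M'\to S^1$ have the same area $a_0$. An oriented disc bundle over the circle is trivial. By Moser's theorem, there is a trivialization $G:D(a_0)\times S^1\to M'$ which preserves the area form of each fibre.

The closed form $G^*\omega-\omega_\bC$ vanishes on the fibres, so it equals $dH\wedge d\tau$ for a function $H$. It also vanishes on the boundary torus, so $H$ depends only on $\tau$ there. Subtracting that function of $\tau$, we may assume $H=0$ on the boundary. Then
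\[ \iota(z,\tau,y):=\big(G(z,\tau),\ y-H(z,\tau)\big) \]
is a symplectomorphism from $D(a_0)\times S^1\times\bR$ to $M'\times\bR$.

Put $H_0:=2\max|H|$ and let $y_0$ be the midpoint of $I$. The tori $\iota(\partial D(a)\times S^1\times\{y_0\})$ for $0<a\le a_0$ are Lagrangian and lie in $M'\times I$. They are tubes for $a<a_0$. For $a=a_0$ we get $\partial M'\times\{y_0\}$, which is joined to any $\partial M'\times\{y\}$ by translation.
\end{proof}

\begin{lem}\label{lem:tubes}
Tubes around freely homotopic unoriented loops in $X$ are Lagrangian isotopic.
\end{lem}

\begin{proof}
Decreasing $a$ is a Lagrangian isotopy, so only the germ of $\iota$ along the loop matters. The map $(\tau,y)\mapsto(-\tau,-y)$ reverses the loop and preserves the tube. Homotopic embedded loops in a 4-manifold are isotopic, and every loop is isotropic. By the isotropic neighbourhood theorem with parameters, we may therefore assume that the two germs agree on the loop.

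By the same theorem, two such germs are isotopic if they induce homotopic trivializations of the symplectic normal bundle. Any change of trivialization is realized by one of the symplectomorphisms
\[ (z,\tau,y)\mapsto(e^{2\pi in\tau}z,\ \tau,\ y-n\pi|z|^2),\qquad n\in\bZ. \]
This only translates the torus $\partial D(a)\times S^1\times\{0\}$ by $-na$ in the $y$-direction. For small $a$, the translation is a Lagrangian isotopy within the domain of the germ.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $H^2(M;\bR)=0$, there are closed 2-forms representing a basis of $H^2(X;\bR)$ which are supported in a compact set $K\subset X\setminus M$. Let $\zeta_k$ be their linear combination in the class $[\omega]-PD(A_k)/k$. Then $\|\zeta_k\|_{C^0}\to0$.

Fix $t_0>H_0/\epsilon$, and let $\delta$ be given by Proposition \ref{prop:inflate}. Neither depends on $k$, so we can choose $k\in\cK$ with $t_0\|\zeta_k\|_{C^0}<\delta$. With the corresponding $\eta$, the forms
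\[ \omega_t:=\omega+t\zeta_k+\frac tk\,\eta,\qquad 0\le t\le t_0, \]
are symplectic and lie in the classes $(1+t)[\omega]$. By Proposition \ref{prop:inflate}(d), $L$ is Lagrangian for each of them. Moser's theorem gives an isotopy $\Phi_t$ with $\Phi_t^*\omega_t=(1+t)\omega$. Then $\Phi_t^{-1}(L)$ is a Lagrangian isotopy in $(X,\omega)$. Rescaling a symplectic form does not change which tori are tubes. So it suffices to join $L$ to a tube in $(X,\omega_{t_0})$.

The tori $\{p=xv\}$ for $0\le x\le x_1$ give a Lagrangian isotopy from $L$ to $\partial M'$. On the collar of $M'$ we have
\[ \omega_{t_0}=\omega|_{M'}+d\tilde y\wedge d\tau,\qquad \tilde y:=y+\frac{t_0m_v}{k}\,\psi_v(y). \]
The coordinate $\tilde y$ ranges over an interval of length at least $t_0m_v/k\ge t_0\epsilon>H_0$. Lemma \ref{lem:slab} now proves the first assertion.

The image in $\pi_1(X)$ of the fundamental group of a tube is generated by its loop. As $\pi_1(X)$ is torsion-free, the conjugacy class of this subgroup determines the loop up to free homotopy and orientation. So the ``if'' part of the second assertion follows from Lemma \ref{lem:tubes}. The ``only if'' part holds for any isotopy.
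\end{proof}

\section{Tori in rational and ruled surfaces}\label{section:examples}

\subsection{Rational surfaces}

\begin{cor}\label{cor:rational}
Let $(X,\omega)$ be one of the following:
\begin{enumerate}[(i)]
\item a closed symplectic toric 4-manifold; or
\item $S^2\times S^2$ or $\CP^2\#n\overline{\CP}{}^2$ with $n\le9$, with any symplectic form.
\end{enumerate}
Then every Lagrangian torus in $X$ is Lagrangian isotopic to a small product torus in a Darboux chart.
\end{cor}

\begin{proof}
These manifolds are simply connected, so we only need $c_1\cdot[\omega]>0$. In case (i), this number is the total area of the toric divisors. In case (ii), we may assume after a diffeomorphism that $c_1$ is standard and that $[\omega]$ lies in the forward cone \cite{ll}. For $S^2\times S^2$ the claim is then clear. For the blow-ups, let $a>0$ be the area of a line and $a_1,\dots,a_n$ the areas of the exceptional classes. Then $\sum a_i^2<a^2$, so $\sum a_i<3a$ by the Cauchy-Schwarz inequality.
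\end{proof}

\subsection{Irrational ruled surfaces}

Every embedded loop has a tube around it. So Theorem \ref{thm:main} identifies the Lagrangian isotopy classes of tori with the free homotopy classes of unoriented loops in $X$. For products, this reads as follows.

\begin{cor}
Let $\Sigma$ be a closed oriented surface of genus $g\ge1$. Give $\Sigma\times S^2$ a product form for which $\Sigma$ has area $b$ and $S^2$ has area $f$, with $b>(g-1)f$. Then Lagrangian isotopy classes of tori correspond bijectively to free homotopy classes of unoriented loops in $\Sigma$. The class of a simple closed curve $\gamma$ corresponds to the product of $\gamma$ with a circle in $S^2$.
\end{cor}

\begin{proof}
We have $c_1\cdot[\omega]=2b+(2-2g)f>0$, and the product of $\gamma$ with a circle is a tube around $\gamma\times\{pt\}$.
\end{proof}

\end{document}
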